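\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\mr}{\mathrm}
\newcommand{\ms}{\mathsf}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\br}{\bar{\rho}}
\newcommand{\vpi}{\varpi}
\newcommand{\vphi}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\Sub}{\mathsf{Sub}}
\newcommand{\Quo}{\mathsf{Quo}}
\newcommand{\gal}[1]{\Gamma_{#1}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
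\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\diag}{diag}

\title[Adjoint Selmer groups without the Taylor--Wiles hypothesis]{Bounds for Adjoint Selmer Groups of Hilbert Modular Forms without the Taylor--Wiles Hypothesis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\rho$ be the $p$-adic Galois representation of a Hilbert modular form of regular weight and arbitrary level over a totally real field $F$. When $[F(\zeta_p):F]>2$, we bound the length of the adjoint Bloch--Kato Selmer group with divisible coefficients by the length of the congruence module. If $\br$ is irreducible there is no error term, and the bound is optimal. If $\br$ is reducible and its semisimplification is not scalar over $F(\zeta_p)$, the error is the depth of reducibility times an explicit sum of local terms; it involves no global Selmer group or class group. We also prove that the adjoint Selmer group with characteristic-zero coefficients vanishes for every such form and every $p$. The proofs use auxiliary primes congruent to $-1$ modulo $p^n$, supercuspidal forms at those primes, and Yoneda products of extensions of Hecke modules.
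\end{abstract}

\maketitle

\section{Introduction}
Fix a totally real field $F$ of degree $d$, a prime $p$, and a regular algebraic cuspidal automorphic representation $\Pi$ of $\mr{GL}_2(\mathbb{A}_F)$. Let $\rho\colon\gal{F}\to\mr{GL}_2(\cO)$ be a lattice in the associated Galois representation, where $\cO$ is the ring of integers of a sufficiently large finite extension $E/\Q_p$, with uniformizer $\vpi$ and residue field $k$. Put $\br=\rho\bmod\vpi$, $W=\ad^0(\rho)$, $W_E=W\otimes E$ and $W_{E/\cO}=W\otimes E/\cO$. Let $S$ consist of the infinite places, the places above $p$, and the places where $\Pi$ ramifies. The Bloch--Kato conjecture suggests three problems of increasing difficulty:
\begin{enumerate}
\item Show that $H^1_g(\gal{F,S},W_E)=H^1_f(F,W_E)$ is zero.
\item Bound $H^1_f(F,W_{E/\cO})$ in terms of congruences between $\Pi$ and other forms.
\item Express its order exactly in terms of $L(\ad^0\Pi,1)$.
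\end{enumerate}

The subject begins with Wiles \cite[Chapter 3]{wiles}, and Diamond--Flach--Guo \cite{dfg} solved (3) in many cases over $\Q$. Both assume the Taylor--Wiles hypothesis, that $\br|_{\gal{F(\zeta_p)}}$ is absolutely irreducible, and both restrict the behavior of $\Pi$ at $p$. Kisin \cite{kisin} and Allen \cite{allen} proved (1) in all weights and levels, under conditions on $\br$. Newton--Thorne \cite{nt} and Thorne \cite{thorne:selmer} require only that $\rho$ remain irreducible over $F(\zeta_{p^\infty})$; a condition of this kind also appears in \cite{ahtw}. This leaves out the forms with complex multiplication by a subfield of $F(\zeta_{p^\infty})$, for which primes congruent to $1$ modulo $p^n$ with regular Frobenius do not see the whole dual Selmer group.

Khare and Patrikis \cite[Theorem 1.1]{kp} recently obtained a bound as in (2) in all weights and levels. They assume $[F(\zeta_p):F]>2$, the Taylor--Wiles hypothesis, and a further condition when $p=5$. They work with a Selmer group $H^1_{\mc{D}_S}(F,W_{E/\cO})\supset H^1_f(F,W_{E/\cO})$ defined by local lifting rings, and bound its length by $c_S+d_r$. Here $c_S$ is the length of the torsion in the cotangent spaces of the local rings at $\rho$, and $d_r$ involves a residual Selmer rank $r$ and several invariants of a Hecke module. They ask for a sharper bound, and for a bound when $\br$ is reducible or Taylor--Wiles sets do not exist. We address both questions.

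Suppose that $d$ is even, so that $\Pi$ transfers to the quaternion algebra ramified exactly at infinity; for odd $d$ see Remark \ref{odd}. Let $\Psi=\Psi_\lambda(M_\emptyset)$ be the congruence module of $\Pi$ at its own level, as in \cite{kp} and \S\ref{setup}. Write $\lg$ for length over $\cO$, and $h^i=\lg H^i$. Let $\kappa$ be the cyclotomic character and $\omega$ its reduction. Let $\nu$ be the least integer such that
\[
\vpi^{\nu}M_2(\cO)\subset\rho(\cO[\gal{F}]).
\]
Thus $\nu=0$ exactly when $\br$ is absolutely irreducible. If $p$ is odd and $\br$ is reducible, Ribet's lemma lets us choose the lattice so that $\br$ is a non-split extension $\left(\begin{smallmatrix}\bar\mu_1&*\\0&\bar\mu_2\end{smallmatrix}\right)$, and then $\vpi^\nu$ generates the reducibility ideal of $\rho$. In this case put $\bar\mu=\bar\mu_1/\bar\mu_2$ and
\[
s_0=\#\{v\in S \text{ finite}:\bar\mu|_{\gal{F_v}}=1\}+\#\{v\in S\text{ finite}:\bar\mu|_{\gal{F_v}}=\omega\}.
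\]
For irreducible $\br$ put $s_0=0$.

\begin{thm}\label{main}
Assume that $d$ is even, that $[F(\zeta_p):F]>2$, and that $\br^{\mr{ss}}(\gal{F(\zeta_p)})$ does not consist of scalars. Choose the lattice so that $\br$ is indecomposable. Then
\[
h^1_f(F,W_{E/\cO})\leq\lg\Psi+\nu(d+s_0),\qquad
h^1_{\mc{D}_S}(F,W_{E/\cO})\leq\lg\Psi+\nu(d+s_0)+c_S.
\]
If $\br$ is irreducible, the condition on $\br^{\mr{ss}}$ is automatic, and
\[
h^1_f(F,W_{E/\cO})\leq\lg\Psi\leq h^1_{\mc{D}_S}(F,W_{E/\cO})\leq\lg\Psi+c_S.
\]
In that case all four numbers are equal when $c_S=0$.
\end{thm}

\begin{thm}\label{vanishing}
For every $F$, $\Pi$ and $p$ we have $H^1_g(\gal{F,S},W_E)=0$. If $d$ is even, then $H^1_f(F,W_{E/\cO})$ is killed by $\vpi^{\lg\Psi+e}$, where $e$ depends only on the image of $\rho\oplus\kappa$.
\end{thm}

\begin{rmk}
Theorem \ref{main} implies the bound of \cite{kp}. In the notation there, $d_r=r(j_\emptyset+a_\emptyset)+b_\emptyset-\lg\Psi$, with $b_\emptyset=\lg(IM_\emptyset/I^2M_\emptyset)\geq\lg\Psi$. By the Greenberg--Wiles formula $I/I^2$ has $r$ generators. So $IM_\emptyset/I^2M_\emptyset$ is a quotient of $(M_\emptyset/IM_\emptyset)^r$ killed by $\vpi^{j_\emptyset}$, and $b_\emptyset\leq r(j_\emptyset+a_\emptyset)$. Hence $d_r\geq2b_\emptyset-\lg\Psi\geq\lg\Psi$.
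\end{rmk}

The method has three ingredients. First, we use auxiliary primes $\q$ of norm congruent to $-1$ modulo $p^n$, whose Frobenius resembles complex conjugation. Thorne \cite{thorne:dihedral} used such primes to prove automorphy in residually dihedral cases, following an idea of Khare \cite{khare}, and controlled the monodromy at $\q$ by Mazur's principle on Shimura curves. We control it instead with supercuspidal forms. On these, the product of the two off-diagonal entries of tame inertia is given by an explicit element of the group ring of $\mr{PGL}_2(\F_q)$. This already proves Theorem \ref{vanishing} (\S\ref{minus}).

Second, each auxiliary prime gives an extension of Hecke modules, and the Yoneda product of these extensions is an integral alternating form on the cotangent space (\S\ref{products}). This is a finite-level version of the congruence ideal in higher codimension of Iyengar--Khare--Manning \cite{ikm,ikm2}, and it is related to Venkatesh's derived Hecke algebra \cite{venkatesh}. Under the Taylor--Wiles hypothesis our bound should also follow by combining \cite{ikm} with patching; the other cases are the main point of this paper.

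Third, when $\br$ is reducible, Hecke operators miss many residual cohomology classes, and a direct argument loses a power of $\vpi^\nu$ for each auxiliary prime. A loss proportional to the number of primes also occurs in the level lowering of Dotto--Thorne \cite{dt}, who work under the same condition on $\bar\mu$. Proposition \ref{form}(2) recovers one factor $\vpi^\nu$ at each prime $\q$, and only local terms remain (\S\ref{bound}).

Frobenius elements are geometric and correspond to uniformizers. We normalize the valuation by $\val(\vpi)=1$.

\section{Setup and preliminary reductions}\label{setup}
Write $\Gamma=\gal{F}$, $W_m=W/\vpi^m$, $\overline{W}=W_1$, $W^*=\Hom_\cO(W,E/\cO)(1)$ and $\overline{W}^*=W^*[\vpi]$. The local conditions $H^1_f$ for $W$, $W_m$, $W_{E/\cO}$ and $W^*$ are propagated from the rational ones. Since $\Pi_v$ is generic, $H^1_f(F_v,W_E)$ equals $H^1_g(F_v,W_E)$ for $v\mid p$, and equals $H^1(F_v,W_E)$ for $v\nmid p$ \cite[\S1]{allen}. We use freely that the Galois representations of cuspidal Hilbert modular forms of regular weight are irreducible, odd and de Rham, and satisfy local--global compatibility at all finite places (see \cite{skinner}).

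\begin{rmk}\label{odd}
A de Rham character of a totally real field has parallel Hodge--Tate weights, so $\rho$ is not induced from a totally real field. If $d$ is odd, choose a totally real quadratic extension $F'/F$, split at $S$ and linearly disjoint from the field cut out by $\rho\oplus\kappa$. The base change of $\Pi$ is cuspidal, and the kernel of restriction to $F'$ is killed by $2$. So the vanishing in Theorem \ref{vanishing} reduces to even degree, and the upper bounds of Theorem \ref{main} hold over $F$ with the right-hand sides computed over $F'$. From now on $d$ is even.
\end{rmk}

Let $D/F$ be the quaternion algebra ramified exactly at infinity. Let $U\subset\mr{GL}_2(\mathbb{A}_F^\infty)$ be the conductor subgroup of $\Pi$, and let $\chi=\kappa\det\rho$ be its $p$-adic central character. Fix any $U_p$-stable lattice $L$ in the algebraic representation given by the weight. For an open subgroup $V\subset U$, let $S(V,\cO)$ be the module of $L$-valued automorphic forms on $D^\times$ of level $V$ and central character $\chi$, as in \cite[\S2]{kp}. Over $\overline{E}$ it decomposes according to automorphic representations $\pi'$. Each has a Galois representation $\rho_{\pi'}$, which is a sum of two characters if $\pi'$ is one-dimensional.

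For $g\in\Gamma$, let $X_g$ act on the $\pi'$-component by $\tr\rho_{\pi'}(g)$. By Chebotarev's theorem this operator lies in the algebra generated by the good Hecke operators $T_v$. Let $M(V)$ be the summand of $S(V,\cO)$ on which every $X_g-\tr\rho(g)$ is topologically nilpotent. The ring
\[
A=\varinjlim_{Y\subset\Gamma\text{ finite}}\cO[[X_g-\tr\rho(g):g\in Y]]
\]
acts compatibly on all the $M(V)$. Let $\T(V)$ be its image in $\End M(V)$, and let $\lambda\colon A\to\T(V)\to\cO$ send $X_g$ to $\tr\rho(g)$. Define $X_a$ for $a\in A[\Gamma]$ by linearity.

Put $M_\emptyset=M(U)$. By multiplicity one, the $\lambda$-eigenvectors in $M_\emptyset$ and in $\Hom_\cO(M_\emptyset,\cO)$ form free modules of rank one. If $\vphi$ and $\vphi^\vee$ are generators, then
\[
\Psi=M_\emptyset/(\cO\vphi+\ker\vphi^\vee)\cong\cO/\vphi^\vee(\vphi).
\]
Call $V$ \emph{small} if the finite groups $(V(\mathbb{A}_F^\infty)^\times\cap g^{-1}D^\times g)/F^\times$ have order prime to $p$. If $V$ is small and $V'$ is normal in $V$, then $M(V')$ is projective over the group ring of $V/V'$ modulo the center, whenever the center acts trivially; see \cite[\S\S1--2]{taylor}. If $[F(\zeta_p):F]>2$, then $U$ is small and we take $V=U$. Otherwise we choose $v_0\notin S$ with $\val(N(v_0)^2-1)$ minimal, and add it to $S$. We then let $V\subset U$ consist of the elements that are upper triangular with equal diagonal entries modulo $v_0$. This subgroup is small, of index $N(v_0)^2-1$. View $\vphi$ in $M(V)$, and compose $\vphi^\vee$ with the trace $M(V)\to M(U)$. Then $\eta=\vphi^\vee(\vphi)$ satisfies
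\begin{equation}\label{eta}
\val(\eta)=\lg\Psi+\val([U:V]),
\end{equation}
and the last term depends only on the image of $\kappa$.

Let $\q\notin S$, and let $V'\subset V$ be a level that is maximal at $\q$. Put $M=M(V')$ and $M_0=M(V'\cap U_0(\q))$. Let $\Tr\colon M_0\to M$ be the trace, and let $w=\left(\begin{smallmatrix}0&1\\ \vpi_\q&0\end{smallmatrix}\right)$. Then $\Tr\circ w=T_\q$ on $M$, and $w^2=\chi(\vpi_\q)$. We need the following standard form of Ihara's lemma.

\begin{lemma}\label{ihara}
The cokernel of $(\Tr,\Tr\circ w)\colon M_0\to M^2$ is killed by $X_g-2$ for every commutator $g\in\Gamma$. If $\br^{\mr{ss}}$ is not a twist of $1\oplus\omega$, then this map is surjective, and $(1,w)\colon M^2\to M_0$ is injective modulo $\vpi$.
\end{lemma}
\begin{proof}
At small level, the Pontryagin dual of a space of forms is the space of forms with values in $\Hom(L,E/\cO)$, and traces are dual to inclusions. So both the dual of the cokernel and the kernel modulo $\vpi$ consist of torsion-valued forms fixed by two adjacent maximal compact subgroups at $\q$, hence by $\mr{SL}_2(F_\q)$. By strong approximation these forms factor through the reduced norm and a finite ray class group. On them $T_v$ acts as $1+N(v)$ times a translation. By Chebotarev's theorem $X_g$ acts as $(1+\kappa(g)^{-1})[g]$, where $g\mapsto[g]$ is a homomorphism to a finite abelian group of operators. Both claims follow.
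\end{proof}

For a cocycle $\xi\colon\Gamma\to W_m$, put $\rho_\xi=(1+\eps\xi)\rho$, where $\eps^2=0$. The homomorphism $A\to(\cO/\vpi^m)[\eps]$ given by $X_g\mapsto\tr\rho_\xi(g)$ has the form $x\mapsto\lambda(x)+\eps\,dx(\xi)$. This defines a linear functional $dx$ on $H^1(F,W_m)$. All derivations below are $\cO$-linear and taken with respect to $\lambda$.

\begin{prop}\label{cocycle}
There is a nonzero $C\in\cO$, depending only on $\rho(\Gamma)$, with the following property. Fix $m$, and let $n$ be sufficiently large. Let $V'\subset V$ agree with $V$ outside a finite set $Q$ disjoint from $S$, and let $\delta\colon\T(V')\to\cO/\vpi^n$ be a derivation. Then there is $\xi\in H^1(\gal{F,S\cup Q},W_m)$, lying in $H^1_f(F_v,W_m)$ for all $v\in S$, with
\[
dx(\xi)\equiv C\delta(x)\pmod{\vpi^m}\qquad(x\in A).
\]
The lower bound on $n$ does not depend on $Q$, $V'$ or $\delta$.
\end{prop}
\begin{proof}
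Put $\Lambda=\cO/\vpi^n\cong\vpi^{-n}\cO/\cO$. The derivation gives a first-order deformation of the pseudocharacter of $\rho$, with constant determinant. By \cite[\S2.2]{nt} there is an integer $k_0$, depending only on $\rho(\Gamma)$, with two properties. First, $p^{k_0}$ times any such deformation comes from a cocycle with values in $\ad\rho\otimes E/\cO$. Second, if a cocycle gives the trivial deformation, then $p^{k_0}$ times it is a coboundary. Apply the second property to $\vpi^n$ times the cocycle given by the first. Since coboundaries are divisible, we obtain a cocycle $\xi\colon\gal{F,S\cup Q}\to W_n$ with $dx(\xi)=C\delta(x)$, where $C=p^{2k_0}$.

Suppose that $\xi\bmod\vpi^m$ violates the condition at some $v\in S$, for a sequence of data with $n\to\infty$. The groups $Z^1(\gal{F_v},W_j)$ are finite, so along a subsequence the restrictions converge to some $\xi_v\in Z^1(\gal{F_v},W)$. To get a contradiction it suffices to show that $\xi_v\in H^1_f(F_v,W)$. This is automatic unless $v\mid p$.

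Let $v\mid p$. Since the weight and the level at $v$ are fixed, all the $\rho_{\pi'}$ become semistable over one finite extension of $F_v$, with weights in one interval (\cite[Lemma 3.3]{kp}; for $p=2$ also, only finitely many inertial types have $V_v$-fixed vectors). Let $\mc{B}$ be the image of $\T(V')[\Gamma]$ in $\prod_{\pi'}\End(\rho_{\pi'})$. It is a lattice in a sum of such representations. The image of $\T(V')[\eps][\Gamma]$ under $\rho_\xi$ contains $\vpi^{2\nu}M_2(\Lambda[\eps])$. If an element $a$ vanishes in $\mc{B}[\eps]$, then $\rho_\xi(a)$ is orthogonal to that image for the trace form, so it is killed by $\vpi^{2\nu}$. Thus $\vpi^{2\nu}\rho_\xi$ defines a $\Gamma$-equivariant map $\mc{B}^2\to M_2(\Lambda[\eps])$ whose image contains $\vpi^{4\nu}M_2(\Lambda[\eps])$. Hence $\rho_\xi\bmod\vpi^{n-4\nu}$ is a subquotient of $\mc{B}^2$.

Liu \cite{liu} proved that a lattice is semistable if all its finite quotients are subquotients of semistable lattices with weights in a fixed interval. Therefore $\rho_{\xi_v}$ is de Rham, as required.
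\end{proof}

\section{Primes congruent to \texorpdfstring{$-1$}{-1}}\label{minus}
We begin with a finite group. Let $q>3$ be an odd prime power prime to $p$. Let $G=\mr{PGL}_2(\F_q)$, with Borel subgroup $B=TN$, and let $e_N\in\cO[G]$ be the idempotent attached to $N$. Choose a generator $\gamma$ of $\F_{q^2}^\times$, and put $\gamma_0=\gamma^{q+1}$. Let $C_+$ and $C_-$ be the sums of the conjugacy classes of $\diag(\gamma_0,1)$ and of $\gamma$, and set
\[
z=q^{-1}(C_+-C_-)-2\in\cO[G].
\]
By the character table, $z+2$ acts by $\mu(\gamma_0)+\mu(\gamma_0)^{-1}$ on $\Ind_B^G\mu$, for any character $\mu$ of $T=\F_q^\times$. It acts by $\mu(\gamma)+\mu(\gamma)^{-1}$ on the cuspidal representation attached to a character $\mu$ of $\F_{q^2}^\times/\F_q^\times$.

Put $\mc{P}=\cO[\mathbb{P}^1(\F_q)]$, let $\Omega=(1-e_N)\mc{P}$ be the module of divisors of degree zero on $\mathbb{A}^1(\F_q)$, and let $\mc{G}=\Ind_B^G\Omega$. This is the Gelfand--Graev representation: over $\overline{E}$ it contains each irreducible representation of dimension greater than one exactly once. The projection $\mc{P}\to\Omega$ and the inclusion $\Omega\to\mc{P}$ induce $j\colon\mc{P}\to\mc{G}$ and $j'\colon\mc{G}\to\mc{P}$. The ring $\End_G(\mc{G})$ has been studied in much greater generality \cite{bk,helm}; we prove the one fact we need.

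\begin{lemma}\label{finite}
The complex
\[
0\to\cO\to\mc{P}\xrightarrow{j}\mc{G}\xrightarrow{z}\mc{G}\xrightarrow{j'}\mc{P}\xrightarrow{\deg}\cO\to0
\]
is exact except at the second $\mc{G}$, where its homology is killed by $q-1$. The composite $j'j$ is zero on constants and is $(q^2-1)/q$ on divisors of degree zero.
\end{lemma}
\begin{proof}
Since $G$ is doubly transitive, the image of $j'$ is $\ker(\deg)$. An element of the kernel of $j$, or of $j$ modulo $\vpi$, is constant on the complement of each point, hence constant. So $j(\mc{P})$ is saturated, and $jj'\not\equiv0\pmod\vpi$. The operator $j'j=\sum_{g\in G/B}g(1-e_N)g^{-1}$ has trace $q^2-1$, which gives the last assertion. The Steinberg representation is the only constituent of $\mc{G}$ killed by $z$. It remains to show that $q-1$ kills the torsion in $\mc{G}/z\mc{G}$.

By the Bruhat decomposition, $e_N\mc{G}\cong\cO[T]$, with $z$ acting as $[\gamma_0]+[\gamma_0]^{-1}-2$. The cokernel of $z$ on this part is $\cO\oplus\cO/(q-1)$.

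Next, $(1-e_N)\mc{G}\cong\Omega\otimes\mc{H}$, where $\mc{H}=\End_G(\mc{G})$ has rank $q$. The eigenvalues of $z+2$ on $\mc{H}$ are the distinct numbers $\zeta+\zeta^{-1}$ with $\zeta^{q\pm1}=1$. So its characteristic polynomial is $D_q(Y)-Y=(Y-2)P(Y)$, where $D_q(\zeta+\zeta^{-1})=\zeta^q+\zeta^{-q}$, and $P(2)=q^2-1$. Comparing on each constituent, we get $P(z+2)=q\,jj'$, which is nonzero modulo $\vpi$. Hence $z$ has only one Jordan block with eigenvalue $0$ on $\mc{H}/\vpi$. Thus $\mc{H}/z\mc{H}$ is cyclic of rank one, and so is free.
\end{proof}

For $v\notin S$, fix a Frobenius lift $\phi_v\in\Gamma$ and a lift $\tau_v$ of a generator of tame inertia. We always take $n$ large enough that $\vpi^n\in2p\cO$, and write $\Lambda=\cO/\vpi^n$. A prime $\q\notin S$ of odd norm $q>3$ is a \emph{$(-1)$-prime of level $n$} if
\[
q+1\equiv\tr\rho(\phi_\q)\equiv0\pmod{\vpi^n}.
\]
Fix one, and drop the subscripts from $\phi$ and $\tau$. Let $V'$, $M$ and $M_0$ be as in Lemma \ref{ihara}. Let $\mc{M}=M(V'\cap U(\q))$, where $U(\q)$ is the principal congruence subgroup. This is a projective $\cO[G]$-module. Take $\gamma$ to correspond to $\tau$ under local class field theory. Local--global compatibility at $\q$ then gives
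\begin{equation}\label{lgc}
X_\tau-2=z\quad\text{on }\mc{M}.
\end{equation}
Put $\ms{N}=\rho_{\pi'}(\tau)-\rho_{\pi'}(\tau)^{-1}$, so that $\ms{N}^2=z(z+4)$. A character of $\F_q^\times$ of $p$-power order is at most quadratic. Hence each $\pi'$ occurring in $\mc{M}$ is of one of three kinds at $\q$:
\begin{itemize}
\item a twist of an unramified representation, and then $\ms{N}=0$;
\item a twist of the Steinberg representation, and then $\ms{N}$ is nilpotent and its image is an eigenline of $\phi$;
\item supercuspidal, and then $\rho_{\pi'}(\phi)$ has trace zero and anticommutes with $\ms{N}$.
\end{itemize}
For odd $p$ the twists are unramified. On the Steinberg part of $M_0$, the eigenvalue of $\phi$ on the image of $\ms{N}$ is that of $U_\q=-w$ (see \cite[\S4.1]{thorne:dihedral}).

Put $\Sigma=\Hom_G(\mc{G},\mc{M})$. Applying $\Hom_G(-,\mc{M})$ to Lemma \ref{finite} gives a complex of $A$-modules
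\begin{equation}\label{Z}
0\to M\to M_0\to\Sigma\xrightarrow{z}\Sigma\xrightarrow{s\mapsto\bar s}M_0\xrightarrow{\Tr}M\to0.
\end{equation}
Since $\Hom_G(-,\cO[G])=\Hom_\cO(-,\cO)$, it is exact except at the second $\Sigma$, where its cohomology is killed by $(q-1)\cO=2\cO$. The composite of $M_0\to\Sigma$ with $s\mapsto\bar s$ is
\begin{equation}\label{composite}
f\longmapsto\tfrac{q-1}{q}\bigl((q+1)f-\Tr f\bigr)\equiv-2\Tr f\pmod{\vpi^n}.
\end{equation}

Let $c$ be a complex conjugation. A group is not the union of two proper subgroups, so some $g'\in\Gamma$ preserves neither eigenline of $\rho(c)$. Then $h=\tr\rho(cg'c^{-1}g'^{-1})-2$ is nonzero. For $g\in\cO[\Gamma]$ put $\ms{n}(g)=X_{g(\tau-\tau^{-1})}$, which lies in $\ker\lambda$.

\begin{prop}\label{derivation}
For every $a\in\cO[\Gamma]$ there is a derivation $\delta\colon\T(V\cap U_0(\q))\to\Lambda$ such that
\[
\delta(\ms{n}(g))=8h\eta\,\tr\bigl(\rho(g)\rho(a\phi-\phi a)\bigr)\qquad(g\in\cO[\Gamma]).
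\]
\end{prop}
\begin{proof}
Take $V'=V$. We use two identities:
\begin{align}
\ms{n}(g\phi)&=-w\,\ms{n}(g)&&\text{on }M_0,\label{id1}\\
\ms{n}(a\phi)\ms{n}(g)-\ms{n}(a)\ms{n}(g\phi)&=z(z+4)X_{g(a\phi-\phi a)}&&\text{on }\mc{M}.\label{id2}
\end{align}
Both can be checked on each $\pi'$. The first follows from the list above. In the second, both sides vanish unless $\pi'_\q$ is supercuspidal. In that case write $\rho_{\pi'}(\phi)=\diag(\alpha,-\alpha)$. Then $\ms{N}$ is antidiagonal, and both sides equal $2\alpha\,\ms{N}_{12}\ms{N}_{21}(a_{21}g_{12}-a_{12}g_{21})$.

Let $M^{\mr{new}}=\ker\Tr\cap\ker(\Tr\circ w)$. Given $f\in M^{\mr{new}}$, choose $s,s'\in\Sigma$ with $\bar s=f$ and $\bar s'=-wf$. By \eqref{id1} and \eqref{Z} there is $s''\in\Sigma$ with
\[
zs''=2\bigl(\ms{n}(a\phi)s-\ms{n}(a)s'\bigr).
\]
Put $\ell(f)=\vphi^\vee(\Tr(w\bar s''))\in\Lambda$. Other choices change $s''$ by an element of $(\ker\lambda)\Sigma+\Sigma[z]$. The first summand contributes nothing to $\ell(f)$. Neither does the second, by \eqref{Z}, \eqref{composite} and the congruence $\lambda(T_\q)\equiv0$. So $\ell\colon M^{\mr{new}}\to\Lambda$ is well defined and $A$-linear.

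By Lemma \ref{ihara} there is $f_0\in M_0$ with $\Tr f_0=0$ and $\Tr(wf_0)=h\vphi$. Then $\delta(x)=\ell((x-\lambda(x))f_0)$ is a derivation. Choose $s_0\in\Sigma$ with $\bar s_0=f_0$. For $f=\ms{n}(g)f_0$, the two identities allow us to take $s=\ms{n}(g)s_0$, $s'=\ms{n}(g\phi)s_0$ and $s''=2(z+4)X_{g(a\phi-\phi a)}s_0$. This gives the formula.
\end{proof}

Let $\mc{L}/F$ be the extension cut out by $W$ and $\kappa$. Write $(\ ,\ )$ for the pairing of $W$ with $W^*$.

\begin{proof}[Proof of Theorem \ref{vanishing}]
Represent a class in $H^1_f(F,W^*)$ by a cocycle $\psi$ killed by $\vpi^m$. Let $\sigma=c\gamma'$, where $c$ is any complex conjugation and $\gamma'\in\gal{\mc{L}}$. For large $n$, Chebotarev's theorem gives a $(-1)$-prime $\q$ of level $n$ with $\psi(\phi)=\psi(\sigma)$ and $\rho(\phi)\equiv\rho(\sigma)\pmod{\vpi^n}$.

Let $\xi$ be the class given by Propositions \ref{derivation} and \ref{cocycle}. We have $d\ms{n}(g)(\xi)=2\tr(\rho(g)\xi(\tau))$, so
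\[
2\vpi^\nu\xi(\tau)=8Ch\eta\vpi^\nu\rho(a\sigma-\sigma a)\quad\text{in }W_m.
\]
The local invariants of $\xi\cup\psi$ vanish away from $\q$, hence also at $\q$. This says that $(\xi(\tau),\psi(\phi))=0$. As $a$ varies, the elements $\rho(a\sigma-\sigma a)$ include all of $\vpi^\nu(c-1)W$. Comparing $\sigma=c\gamma'$ with $\sigma=c$, we find that $8Ch\eta\vpi^{2\nu}\psi(\gamma')$ annihilates $W'=\sum_c(c-1)W$.

The submodule $W'$ has finite index in $W$. Otherwise the semisimple module $W_E$ would have a nonzero submodule fixed by every $c$. It would be the line through $\rho(c)$, and $\rho$ would be induced from a totally real field, contrary to Remark \ref{odd}. So a constant multiple of $\eta\psi$ is inflated from $\Gal(\mc{L}/F)$.

The Lie algebra of the projective image of $\rho$ is a $\Q_p[\Gamma]$-submodule of $W_E$, so it has no nonzero coinvariants. Hence no nonzero power of $\kappa$ factors through that image. Thus some $\zeta\in\Gamma$ acts trivially on $W$ and has $\kappa(\zeta)\neq1$. It is central in $\Gal(\mc{L}/F)$, so $\kappa(\zeta)-1$ kills $H^1(\mc{L}/F,W^*)$. In view of \eqref{eta}, $H^1_f(F,W^*)$ is killed by $\vpi^{\lg\Psi+e}$, with $e$ as claimed. In particular $H^1_f(F,W_E(1))=0$.

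In the Greenberg--Wiles formula for $W_E$, the places above $p$ contribute $d$, the infinite places contribute $-d$, and all other terms vanish. So $H^1_f(F,W_E)=0$ too. Finally, the finite groups $H^1_f(F,W_{E/\cO})$ and $H^1_f(F,W^*)$ are dual under Flach's pairing \cite{flach}.
\end{proof}

\section{Taylor--Wiles primes and products of extensions}\label{products}
We now assume the hypotheses of Theorem \ref{main}. Then $p$ is odd, $V=U$, and the second part of Lemma \ref{ihara} applies. After an unramified extension of $E$, which changes no lengths, $k$ contains all eigenvalues of $\br$.

A \emph{Taylor--Wiles prime of level $n$} is a prime $v\notin S$ such that $N(v)\equiv1\pmod{\vpi^n}$ and $\br(\phi_v)$ has distinct eigenvalues. Fix a set $Q$ of $s$ $(-1)$-primes and a set $Q'$ of $r$ Taylor--Wiles primes, all of level $n>\nu$. Put $N=r+s$. For each $v\in Q\cup Q'$, order the two eigenvalues of $\br(\phi_v)$.

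By Hensel's lemma, $Y^2-X_{\phi_v}Y+\det\rho(\phi_v)$ has correspondingly ordered roots $\ms{a}_v,\ms{b}_v\in A$. The element $\ms{e}_v=(\phi_v-\ms{b}_v)/(\ms{a}_v-\ms{b}_v)$ of $A[\Gamma]$ acts in every $\rho_{\pi'}$ and every $\rho_\xi$ as the projector onto the first eigenline of $\phi_v$. For $a,a'\in\cO[\Gamma]$ put
\[
\langle a,a'\rangle_v=X_{\ms{e}_va(1-\ms{e}_v)a'}\in A.
\]
In an eigenbasis of $\phi_v$ this is the product of matrix entries $a_{12}a'_{21}$.

For $\q\in Q$, let $\alpha_\q\in\cO$ be the square root of $\chi(\vpi_\q)$ that lifts the first eigenvalue. We suppose given $g_\q\in\cO[\Gamma]$ such that $u_\q=\langle g_\q,g_\q\rangle_\q$ satisfies $\val\lambda(u_\q)=\nu$; it will be chosen in \S\ref{bound}. For $\q\in Q$ and $v\in Q'$ set
\[
x_\q=q+1-\alpha_\q^{-1}X_{\phi_\q},\qquad y_\q=\langle\tau_\q,g_\q\rangle_\q,\qquad y_v=X_{(2\ms{e}_v-1)\tau_v}.
\]
Let $\T_Q=\T(V')$, where $V'$ has principal congruence level at every prime of $Q\cup Q'$. Put
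\[
R=\T_Q/\bigl(\vpi^n,\ \langle g_\q,\tau_\q\rangle_\q:\q\in Q\bigr),\qquad\mf{p}=\ker(\lambda\colon R\to\Lambda).
\]
The images of $x_\q$, $y_\q$ and $y_v$ lie in $\mf{p}$. The following proposition is our automorphic input.

\begin{prop}\label{form}
There is an alternating $N$-linear form $\theta\colon(\mf{p}/\mf{p}^2)^N\to\Lambda$ with the following properties.
\begin{enumerate}
\item $\theta((y_v)_{v\in Q\cup Q'})$ is a unit multiple of $\vpi^{s\nu}\eta$.
\item Suppose $r\geq s$ and $n\geq2s\nu$. For $\q\in Q$ let $t_\q=\langle a_\q,g_\q\rangle_\q$, where $a_\q\in\cO[\Gamma]$ satisfies $\rho(a_\q)=0$. Then for all $f_1,\dots,f_{r-s}\in\mf{p}$,
\[
\theta\bigl((x_\q)_{\q\in Q},(t_\q)_{\q\in Q},f_1,\dots,f_{r-s}\bigr)\in\vpi^{s\nu}\Lambda.
\]
\end{enumerate}
\end{prop}

We first describe the construction at each kind of prime. Signs play no role and will be ignored.

Let $v\in Q'$, and let $\Delta_v$ be the maximal $p$-quotient of the multiplicative group of its residue field. Let $U_\Delta(v)\subset U_0(v)$ be the subgroup on which the ratio of the diagonal entries is trivial in $\Delta_v$. For any $V'\subset V$ maximal at $v$, let $M_v$ be the summand of $M(V'\cap U_\Delta(v))$ on which $U_v-\ms{a}_v$ is topologically nilpotent. It is free over $\cO[\Delta_v]$, and only principal series at $v$ occur in it. The element $y_v$ acts on it as $\delta-\delta^{-1}$ for a generator $\delta$ of $\Delta_v$ (see \cite[\S\S1--2]{taylor}).

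The trace identifies the coinvariants $(M_v)_{\Delta_v}$ with $M(V')$, whether or not $\br$ is irreducible. Indeed the ranks agree, and $\Tr\circ(U_v-\ms{b}_v)=N(v)T_v-(N(v)+1)\ms{b}_v$ is invertible on $M(V')$. Base change along $\delta\mapsto1+\eps$ therefore gives an extension
\begin{equation}\label{tw}
0\to M(V')/\vpi^n\to M_v\otimes_{\cO[\Delta_v]}\Lambda[\eps]\to M(V')/\vpi^n\to0,
\end{equation}
on which $y_v$ acts as $2\eps$. It is compatible with all operators at other primes.

Now let $\q\in Q$. We omit the subscript $\q$, and reduce the modules of \S\ref{minus} modulo $\vpi^n$ without changing their names. Write $M_0=M^+\oplus M^-$, where $w=\mp\alpha$ on $M^\pm$, and let $i=1-\alpha^{-1}w\colon M\to M^+$. Checking on each $\pi'$ in characteristic zero, we find:
\begin{itemize}
\item $\Tr\circ i=x$ on $M$, and $i\circ\Tr=x$ on $M^+$;
\item $\langle a,\tau\rangle$ kills $M$ and $M^+$, while $\langle\tau,a\rangle$ kills $M$ and $M^-$;
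\item $\langle\tau,\tau\rangle=z(z+4)/4$ on $\mc{M}$.
\end{itemize}
Define
\[
\Sub=[M^+\xrightarrow{\Tr}M]\ \text{ in degrees }0,1,\qquad\Quo=[M\xrightarrow{i}M^+]\ \text{ in degrees }-1,0.
\]
By Lemma \ref{ihara} their only cohomology groups are $M^{\mr{sub}}=\ker\Tr$ and $M^{\mr{quo}}=M^+/iM$, in degree zero. Let $\partial\colon M\to\Sub[1]$ be the inclusion of the term of degree one.

Let $\ms{Z}$ be the complex \eqref{Z}, placed in degrees $-3,\dots,2$. It is acyclic because $p$ is odd. There is an inclusion $\iota\colon\Sub[-1]\to\ms{Z}$. By \eqref{composite} there is also a chain map $\iota'\colon\ms{Z}\to\Quo[1]$. It is $-\Tr$ in degree $-2$, and in degree $-1$ it sends $s$ to the $M^+$-component of $\bar s$. Put $\Sub'=\cone(\iota)$ and $\Quo'=\cone(\iota')[-1]$. The natural maps $\Sub'\to\Sub$ and $\Quo\to\Quo'$ are quasi-isomorphisms.

As graded modules, $\Sub'=\Sub\oplus\ms{Z}$ and $\Quo'=\ms{Z}\oplus\Quo$. Since $\langle a,\tau\rangle$ kills $\Sub$ and $\Quo$, multiplication by $\langle a,\tau\rangle$ on the summand $\ms{Z}$ is a chain map
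\[
\ell(a)\colon\Sub'\to\Quo'.
\]
One should think of $\ell(a)$ as the ratio $a_{12}/\tau_{12}$.

\begin{lemma}\label{ell}
We have $u\,\ell(a)=\langle a,g\rangle\,\ell(g)$. For $m\in M^+$, the map $M^{\mr{sub}}\to M^{\mr{quo}}$ induced by $\ell(g)$ sends $ym$ to $\pm um$.
\end{lemma}
\begin{proof}
The first claim is the identity $\langle g,g\rangle\langle a,\tau\rangle=\langle a,g\rangle\langle g,\tau\rangle$. For the second, Lemma \ref{ihara} gives $m^-\in M^-$ with $\Tr(m+m^-)=0$. Choose $s_1\in\Sigma$ with $\bar s_1=m+m^-$. Then $ys_1$ lifts $ym$, and
\[
\langle g,\tau\rangle ys_1=u\langle\tau,\tau\rangle s_1=z\cdot\tfrac{z+4}{4}us_1.
\]
So the image of $ym$ is $\pm\iota'(\frac{z+4}{4}us_1)=\pm um$.
\end{proof}

These constructions use only $A$ and $\mr{GL}_2(F_\q)$, so they commute for different $\q$. Given one complex $\ms{C}_\q$ of this kind for each $\q\in Q$, we can apply all of them to the forms modulo $\vpi^n$ and take the total complex, which we write $\prod_\q\ms{C}_\q$. The forms of principal congruence level at $Q$ are projective over $\Lambda[\prod_\q\mr{PGL}_2(\F_q)]$. Hence the total complex has $\Lambda$-free terms, and it is acyclic if one factor is $\ms{Z}$. For the same reason, each extension \eqref{tw} gives a natural self-extension of the total complex. Composing these over $v\in Q'$ gives a natural morphism $\beta\colon\ms{C}\to\ms{C}[r]$ in the derived category, for every total complex $\ms{C}$.

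For $J\subset Q$ put $\ms{C}^J=\prod_{\q\in J}\Quo_\q\prod_{\q\notin J}\Sub_\q$. This is a complex of $R$-modules. By Lemma \ref{ihara}, any \emph{one} factor can be replaced by its $H^0$. We do not claim this for two factors at once, which is why we keep the complexes. It follows that the cohomology of $\ms{C}^J$, and of $\ms{C}^J\otimes k$, lies
\begin{equation}\label{amplitude}
\text{in degrees}\geq1-|J|\ \text{ if }J\neq\emptyset,\qquad\text{in degrees}\leq s-|J|-1\ \text{ if }J\neq Q.
\end{equation}

For $\q\notin J$, the chain map $\ell(g_\q)$ gives a morphism $L_\q\colon\ms{C}^J\to\ms{C}^{J\cup\{\q\}}$ in the derived category of $\T_Q/\vpi^n$. It commutes with $\beta$, and with the morphisms $L$ and $\partial$ at other primes. Truncating in the $\q$-direction shows that $L_\q$ is also represented by the zigzag
\begin{equation}\label{zigzag}
\Sub\xleftarrow{\sim}M^{\mr{sub}}\longrightarrow M^{\mr{quo}}\xleftarrow{\sim}\Quo,
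\end{equation}
with the other factors left unchanged. This zigzag consists of complexes of $R$-modules.

\begin{proof}[Proof of Proposition \ref{form}]
Since $\lambda(x_\q)=0$ in $\Lambda$, the functional $\vphi^\vee\circ\prod_\q\Tr_\q$ is a chain map $\ms{C}^Q\to\Lambda$. We again call it $\vphi^\vee$. Let $\Theta\in\Ext^N_R(\Lambda,\Lambda)$ be the composite
\[
\Lambda\xrightarrow{\vphi}M_\emptyset/\vpi^n\xrightarrow{\prod\partial_\q}\ms{C}^\emptyset[s]\xrightarrow{\beta}\ms{C}^\emptyset[N]\xrightarrow{\prod L_\q}\ms{C}^Q[N]\xrightarrow{\vphi^\vee}\Lambda[N].
\]
For a tuple $f$ of ring elements, write $K(f;\ms{C})$ for the tensor product of $\ms{C}$ with the Koszul complex on $f$, the latter placed in nonpositive degrees. For $f\in\mf{p}^N$, define $\theta(f)$ to be the scalar by which $\Theta$ maps $H^{-N}K(f;\Lambda)=\Lambda$ to $H^0K(f;\Lambda)=\Lambda$.

To see that $\theta$ is an alternating form on $\mf{p}/\mf{p}^2$, restrict $\Theta$ to a polynomial ring that surjects onto $R$. There it is a sum of products $\delta_1\cdots\delta_N$ of classes in $\Ext^1$, that is, of derivations. Such a product takes the value $\pm\det(\delta_i(f_j))$.

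(1): Reorder the composite so that $\beta$ comes first, followed by the morphisms $L_\q\partial_\q$ one at a time. Each step is then the connecting map of an extension at a single prime $v$. That extension is killed by $y_{v'}$ for every later prime $v'$, because the level at $v'$ is still maximal. So at each stage our class is an element $m$ of degree zero times the product of the remaining Koszul generators, and the step at $v$ replaces $m$ by $y_v$ times a lift of $m$.

For $v\in Q'$ this multiplies $m$ by $2$. For $\q\in Q$ the extension is the push-out of $0\to M^{\mr{sub}}\to M^+\to M\to0$ along $\ell(g_\q)$. By Lemma \ref{ell}, the step replaces $m$ by $\pm u_\q\tilde m$, where $\Tr_\q\tilde m=m$. Hence $\theta(y)=\pm2^r\eta\prod_\q\lambda(u_\q)$.

(2): We first remove the variables $x_\q$. The maps $i$ and $\Tr$ are null-homotopies of $x_\q$ on $\Sub_\q$ and $\Quo_\q$. They make each $\ms{C}^J$ a differential graded module over the Koszul algebra on $x=(x_\q)$. Give $M^{\mr{sub}}$, $M^{\mr{quo}}$ and $\Lambda$ the zero homotopy. The extensions defining $\beta$, the zigzags \eqref{zigzag}, and $\vphi^\vee$ all respect these structures. So they commute with the action maps $K(x;\ms{C})\to\ms{C}$.

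The action map sends $\vphi$ times the top Koszul generator to $\pm\vphi'$, where
\[
\vphi'=\Bigl(\prod_\q i_\q\Bigr)\vphi\in H^0(\ms{C}^\emptyset).
\]
This is a $\lambda$-eigenvector, and $\ms{C}^\emptyset$ has no terms in negative degrees. So $\vphi'$ defines a class in $H^{-r}K(t,f;\ms{C}^\emptyset)$. We conclude that $\pm\theta(x,t,f)$ is the image of this class under $\vphi^\vee\circ(\prod L_\q)\circ\beta$.

Write $B_\q=\ell(a_\q)$, and now let $L_\q$ denote the chain map $\ell(g_\q)$. Lemma \ref{ell} gives $u_\q B_\q=t_\q L_\q$. Consider
\[
\ms{K}=\prod_\q\cone(B_\q)\xrightarrow{\ (1,u)\ }\ms{K}'=\prod_\q\cone(t_\q L_\q)\xleftarrow{\ (1,L)\ }\ms{K}''=\prod_\q\cone(t_\q|\Sub'_\q),
\]
where a pair lists the maps on the source and on the target of each cone. There are also maps $(u,1)\colon\ms{K}'\to\ms{K}$ and $(L,1)\colon\ms{K}'\to\prod_\q\cone(t_\q|\Quo'_\q)\simeq K(t;\ms{C}^Q)$. Note that $\ms{K}''\simeq K(t;\ms{C}^\emptyset)$.

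Each of $\ms{K}$ and $\ms{K}'$ is filtered, with graded pieces quasi-isomorphic to the $\ms{C}^J[s-|J|]$. The piece $J=\emptyset$ is a quotient, and the piece $J=Q$ is a subcomplex. By \eqref{amplitude}, each of these two complexes has cohomology only in degrees $[-s,0]$, its $H^{-s}$ injects into $H^0(\ms{C}^\emptyset)$, and its $H^0$ is a quotient of $H^0(\ms{C}^Q)$.

Since the $t_\q$ kill $\vphi'$, it lifts to $H^{-s}(\ms{K}'')$, and hence to $H^{-s}(\ms{K}')$. Applying $(u,1)$, we see that $\vpi^{s\nu}\vphi'$ lifts to $H^{-s}(\ms{K})$. Let $\ms{R}\subset\ms{K}$ be the kernel of the projection to the piece $J=\emptyset$. The obstruction to lifting $\vphi'$ itself is then an element of $H^{1-s}(\ms{R})$ killed by $\vpi^{s\nu}$. By \eqref{amplitude}, $\ms{R}$ is homotopy equivalent to a complex of free $\Lambda$-modules in degrees $\geq1-s$. So the obstruction vanishes modulo $\vpi^{n-s\nu}$. As $n-s\nu\geq s\nu$, we may reduce everything modulo $\vpi^{n-s\nu}$ and assume that $\vphi'$ lifts to $H^{-s}(\ms{K})$.

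By the injectivity just noted, the lifts of $\vphi'$ to $\ms{K}$ and $\ms{K}''$ are killed by the $f_i$ and have the same image in $\ms{K}'$. So they define classes in $H^{-r}K(f;-)$. Applying $\beta$ gives
\[
b\in H^0K(f;\ms{K}),\qquad b''\in H^0K(f;\ms{K}''),
\]
with a common image $b'\in H^0K(f;\ms{K}')$. Evaluate $b'$ by means of $(L,1)$ followed by $\vphi^\vee$. Starting from $b''$, the result is $\pm\theta(x,t,f)$. On the other hand, $b$ comes from some $m\in H^0(\ms{C}^Q)$, so the result is also $\vphi^\vee(m)\prod_\q\lambda(u_\q)$. This is divisible by $\vpi^{s\nu}$.
\end{proof}

\section{The main bound}\label{bound}
We keep the hypotheses and notation of \S\ref{products}. Write $E_{ij}$ for the matrix units. In an ordered eigenbasis of $\rho(\phi_v)$, let $\ms{r}_v\in W$ be $E_{12}$ if $v\in Q$, and $\diag(1,-1)$ if $v\in Q'$.

For $m\leq n$, we impose at $v\in Q\cup Q'$ the local condition that $\xi(\tau_v)$ be a multiple of $\ms{r}_v$, and we write $\xi(\tau_v)=\res_v(\xi)\ms{r}_v$. This condition is a free $\cO/\vpi^m$-module of rank two, and $\res_v$ maps it onto $\cO/\vpi^m$ with kernel the unramified classes. Its annihilator consists of the unramified classes $\psi$ with $(\ms{r}_v,\psi(\phi_v))=0$. We say that $v$ \emph{detects} an unramified class $\psi$ if this pairing is nonzero.

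Fix a complex conjugation $c$ and a basis in which $\rho(c)$ is diagonal. If $\br$ is reducible, order the basis so that
\[
\rho(\cO[\Gamma])=\begin{pmatrix}\cO&\cO\\ \vpi^\nu\cO&\cO\end{pmatrix},
\quad\text{and fix }g\in\cO[\Gamma]\text{ with }\rho(g)=\begin{pmatrix}0&1\\ \vpi^\nu&0\end{pmatrix}.
\]
In this case $\overline{W}$ has a filtration $\mf{n}\subset\mf{b}\subset\overline{W}$ by the strictly upper triangular and upper triangular matrices. The graded pieces are $\bar\mu$, $1$ and $\bar\mu^{-1}$.

\begin{lemma}\label{primes}
For every large $n$ there are sets $Q$ and $Q'$ of level $n$, of sizes bounded independently of $n$, which detect every nonzero class in $H^1(\gal{F,S},\overline{W}^*)$. Moreover $H^0(F,\overline{W}^*)=0$.

If $\br$ is reducible, we can also arrange the following.
\begin{enumerate}
\item For $\q\in Q$, the matrix $\rho(\phi_\q)$ is a scalar times $\rho(c)$ modulo $\vpi^n$. Write $Q=Q_+\sqcup Q_-$, according as $\ms{r}_\q$ is congruent to $E_{12}$ or to $E_{21}$ in our fixed basis.
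\item Restriction to the primes of $Q_\pm$ is injective on $H^1(\gal{F,S},\bar\mu^{\mp1}\omega)$.
\item Restriction to the primes of $Q'$ is injective on $H^1(\gal{F,S\cup Q},\omega)$, and $r\geq s$.
\end{enumerate}
\end{lemma}
\begin{proof}
Call $\sigma\in\Gamma$ \emph{usable} if either $\kappa(\sigma)=-1$ and $\tr\rho(\sigma)=0$, or $\kappa(\sigma)=1$ and $\br(\sigma)$ has distinct eigenvalues. Frobenius elements close to a usable $\sigma$ give auxiliary primes of any level. If $\sigma$ is usable, so is $\sigma\gamma'$ for every $\gamma'\in\gal{\mc{L}}$. So to detect $\psi$, it suffices to find a usable $\sigma$ whose direction $\ms{r}$ pairs nontrivially with $\psi(\gal{\mc{L}})$.

Suppose that $\br$ is irreducible. By Dickson's classification, every cyclic quotient of its projective image has order at most $3$, whereas $\omega$ has even order at least $4$. The projective images of $\rho$ and $\br$ differ by a pro-$p$ group. Hence some $\zeta\in\Gamma$ acts trivially on $W$ and has $\omega(\zeta)\neq1$. It follows that $H^i(\mc{L}/F,\overline{W}^*)=0$ for $i=0,1$.

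Identify $\overline{W}^*$ with $\overline{W}(1)$. For $\psi\neq0$, the span of $\psi(\gal{\mc{L}})$ is then a nonzero submodule $X\subset\overline{W}$. If a usable $\sigma$ of the first kind acts nontrivially on $X$, then one of the two orderings of its eigenvalues works. So we may suppose that $c$ fixes $X$. Then $X$ is the line through $\br(c)$, and $\Gamma$ acts on it by a quadratic character $\delta$. There are two cases.
\begin{itemize}
\item If $\delta$ is nontrivial on $\gal{F(\zeta_p)}$, choose $\sigma$ of pro-order prime to $p$ with $\delta(\sigma)=\omega(\sigma)=-1$. Then $\br(\sigma)$ has projective order two, and hence so does $\rho(\sigma)$. So $\sigma$ is usable, and it acts nontrivially on $X$.
\item Otherwise $\br(\gal{F(\zeta_{p^\infty})})$ is diagonal. It is not scalar, since the projective image of $\br$ is not cyclic. Any non-scalar element is usable, with $\ms{r}\equiv\pm\br(c)$.
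\end{itemize}

Suppose that $\br$ is reducible. Since $\bar\mu$ is not a power of $\omega$, the characters $\bar\mu^{\pm1}\omega$ are nontrivial, so $H^0(F,\overline{W}^*)=0$. The group $\Gal(\mc{L}/F)$ has a normal pro-$p$ subgroup of index prime to $p$. This subgroup is filtered by subgroups of the modules $\bar\mu$, $1$ and $\bar\mu^{-1}$. None of these has a nonzero equivariant map to $\bar\mu^{\pm1}\omega$, because $\bar\mu$ is odd while $\bar\mu^{\pm1}\omega$ is even and nontrivial. Thus $H^1(\mc{L}/F,\bar\mu^{\pm1}\omega)=0$, and the elements $c\gamma'$ supply primes satisfying (1) and (2).

A nonzero class in $H^1(F,\omega)$ remains nonzero over the abelian extension cut out by $\bar\mu$ and $\kappa$. Also $\bar\mu$ is nontrivial on $\gal{F(\zeta_{p^\infty})}$. This supplies the primes for (3). Their number is bounded, because $\dim H^1(\gal{F,S\cup Q},\omega)\leq\dim H^1(\gal{F,S},\omega)+s$. Finally, the filtration on $\overline{W}$ splits at each auxiliary prime, compatibly with the local condition. So (2) and (3) give the first assertion by d\'evissage.
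\end{proof}

Fix such sets. If $\br$ is reducible, take $g_\q=g$. If $\br$ is irreducible, choose $g_\q$ with $\rho(g_\q)=E_{12}+E_{21}$ in the eigenbasis of $\phi_\q$, and put $Q_+=\emptyset$. Write $s_\pm=|Q_\pm|$.

Let $H_m\subset H^1(\gal{F,S\cup Q\cup Q'},W_m)$ be the Selmer group defined by $H^1_f$ at $S$ and by the above conditions at $Q\cup Q'$. Its dual Selmer group vanishes by Lemma \ref{primes}, and $H^0(F,\overline{W})=0$. The Greenberg--Wiles formula \cite[\S2.3]{ddt} therefore gives $\lg H_m=Nm$. Since $H^1_f(F_v,W)$ is saturated in $H^1(F_v,W)$, we have $H_m[\vpi]\cong H_1$. Hence $H_m$ is free of rank $N$ over $\cO/\vpi^m$, and $H_m\otimes k=H_1$. For the same reason,
\begin{equation}\label{kernel}
\ker\bigl(\res\colon H_m\to(\cO/\vpi^m)^N\bigr)=H^1_f(F,W_{E/\cO})[\vpi^m].
\end{equation}
Choose a basis of $H_m$, so that any $N$ functionals have a determinant. Up to units, $dy_v$ is $\vpi^\nu\res_v$ for $v\in Q_+$, and is $\res_v$ for the other auxiliary primes. So, up to a unit,
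\begin{equation}\label{dy}
\det(dy)=\vpi^{s_+\nu}\det(\res).
\end{equation}

\begin{lemma}\label{coordinates}
Suppose that $\br$ is reducible. There is a tuple $(x,t,f)$ of elements of $A$, of the shape in Proposition \ref{form}(2), such that $\det(dx,dt,df)$ divides $\vpi^{(s_++d+s_0)\nu}$.
\end{lemma}
\begin{proof}
Let $\mf{a}$ be the kernel of $\rho$ on $\cO[\Gamma]$, and write $\rho_\xi(a)=\rho(a)+\eps D_\xi(a)$. For $a\in\mf{a}$, the matrix $D_\xi(a)$ depends only on the class of $\xi$. Let $\mc{F}_0$, $\mc{F}_1$ and $\mc{F}_2$ be the modules of functionals on $H_m$ given by its $(2,1)$, $(1,1)$ and $(1,2)$ entries, as $a$ ranges over $\mf{a}$. Multiplying $a$ by $g$ on either side shows that
\[
\vpi^\nu\mc{F}_1\subset\mc{F}_0\subset\mc{F}_1,\qquad\vpi^\nu\mc{F}_2\subset\mc{F}_1\subset\mc{F}_2.
\]
By a suitable choice of $a_\q$, we can make $dt_\q$ any element of $\mc{F}_0$ if $\q\in Q_-$, and any element of $\vpi^\nu\mc{F}_2$ if $\q\in Q_+$. Every element of $\mc{F}_1$ has the form $dX_a$ with $a\in\mf{a}$.

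Next we find the common zeros of these functionals on $H_1$. Normalize cocycles by $\xi(c)=0$. Then $D_\xi$ kills the two idempotents $e_1,e_2\in\{(1\pm c)/2\}$ that lift $E_{11}$ and $E_{22}$. Put $g_{12}=e_1ge_2$ and $g_{21}=e_2ge_1$. The module $\cO[\Gamma]$ is spanned by $\mf{a}$, $e_1$, $e_2$, $g_{12}$ and $g_{21}$. There are scalars $b,b'\in k$ with
\[
D_\xi(g_{12})=bE_{12},\qquad D_\xi(g_{21})=b'E_{21},\qquad D_\xi(g_{12}g_{21}-\vpi^\nu e_1)=b'E_{11},
\]
and the last argument lies in $\mf{a}$. The anti-involution $\sigma\mapsto\det\rho(\sigma)\sigma^{-1}$ of $\cO[\Gamma]$ preserves $\mf{a}$, and exchanges the diagonal entries of $D_\xi$. We deduce three facts.
\begin{itemize}
\item If $\mc{F}_0$ kills $\xi$, then the image of $\xi$ in $H^1(F,\bar\mu^{-1})$ is determined by $b'$, so it lies in a fixed line.
\item If $\mc{F}_1$ kills $\xi$, then $b'=0$ and $\xi$ takes values in $\mf{n}$.
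\item If $\mc{F}_2$ kills $\xi$, then $D_\xi$ is inner, so the class of $\xi$ is zero.
\end{itemize}

Write $s_0=s_0'+s_0''$ for the two terms in the definition of $s_0$. A class in $H_1$ with values in $\mf{n}$ is unramified at $Q_-\cup Q'$. By Lemma \ref{primes}(2) and the Greenberg--Wiles formula,
\[
\dim H^1(\gal{F,S\cup Q_+},\bar\mu)=s_++d+s_0''.
\]
The extension class of $\br$ lies in this space and maps to zero in $H^1(F,\overline{W})$. Writing bars for images in the dual of $H_1$, we conclude that $\overline{\mc{F}}_2$ is the whole dual, and that
\begin{equation}\label{codim}
\operatorname{codim}\overline{\mc{F}}_1\leq s_++d+s_0''-1.
\end{equation}

Now impose the zero condition at $S$ on each subquotient of the filtration, and the induced conditions at $Q\cup Q'$. By Lemma \ref{primes} all the dual Selmer groups vanish. By Poitou--Tate duality, Selmer classes for $\overline{W}/\mf{b}$ then lift to Selmer classes for $\overline{W}$, and those for $\mf{b}/\mf{n}$ lift to $\mf{b}$. All these lifts give classes in $H_1$. The Selmer group of $\overline{W}/\mf{b}=\bar\mu^{-1}$ has dimension $s_--s_0'$, so
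\begin{equation}\label{dim}
\dim\overline{\mc{F}}_0\geq s_--s_0'-1.
\end{equation}
By Lemma \ref{primes}(3) and duality, Selmer classes for $\mf{b}/\mf{n}=k$ take arbitrary values on $(\phi_\q)_{\q\in Q}$. On a lift to $\mf{b}$, the functional $dx_\q$ is a unit multiple of the value at $\phi_\q$, and $\mc{F}_0$ vanishes. Hence the $dx_\q$ are linearly independent modulo $\overline{\mc{F}}_0$.

Complete the $dx_\q$ to a basis of the dual of $H_m$ by $r$ further functionals. Take first as many as possible from $\mc{F}_0$, then as many as possible from $\mc{F}_1$, and the rest from $\mc{F}_2$. We want the first $s_-$ of them to lie in $\mc{F}_0$, and all but the last $s_+$ to lie in $\mc{F}_1$. Multiplying a functional by $\vpi^\nu$ moves it from $\mc{F}_i$ into $\mc{F}_{i-1}$. By \eqref{codim} and \eqref{dim}, at most
\[
(d+s_0''-1)+(s_0'+1)=d+s_0
\]
such multiplications suffice. Now realize the first $s_-$ functionals as the $dt_\q$ for $\q\in Q_-$, and the next $r-s$ as the $df_i$. Realize $\vpi^\nu$ times the last $s_+$ as the $dt_\q$ for $\q\in Q_+$.
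\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $m$ large, and then take $n$ large enough for Propositions \ref{cocycle} and \ref{form}. We choose an $N$-tuple $f^\circ$ of elements of $A$ that map into $\mf{p}$. If $\br$ is reducible, it is the tuple of Lemma \ref{coordinates}. If $\br$ is irreducible, a deformation of $\br$ is determined by its trace \cite{carayol}, so we can arrange that $df^\circ$ is a basis of the dual of $H_m$. In both cases $\Delta=\det(df^\circ)$ satisfies
\begin{equation}\label{two}
\val\Delta\leq(s_++d+s_0)\nu,\qquad\theta(f^\circ)\in\vpi^{s\nu}\Lambda.
\end{equation}

Fixing all but one argument of $\theta$ gives a derivation of $\T_Q$ that kills each $\langle g_\q,\tau_\q\rangle_\q$. Let $\xi$ be the class attached to it by Proposition \ref{cocycle}. In the eigenbasis of $\phi_\q$ we have $\rho(g_\q)_{12}\,\xi(\tau_\q)_{21}=0$. The relation between Frobenius and tame inertia forces $\xi(\tau_\q)$ to be antidiagonal for $\q\in Q$, and $\xi(\tau_v)$ to be diagonal for $v\in Q'$. So $\vpi^\nu\xi\in H_m$. It follows that $C\vpi^\nu\theta(f)\bmod\vpi^m$ depends only on the functionals $df_i$ on $H_m$.

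By Cramer's rule, the functionals $\Delta\,dy_v$ are linear combinations of the $df_i^\circ$, with a matrix of determinant $\Delta^{N-1}\det(dy)$. Therefore
\[
C\vpi^\nu\Delta^{N-1}\bigl(\Delta\,\theta(y)-\det(dy)\,\theta(f^\circ)\bigr)\equiv0\pmod{\vpi^m}.
\]
(If $N=0$, the Selmer group vanishes by \eqref{kernel}.) By \eqref{two} and Proposition \ref{form}(1), the valuation of $C\vpi^\nu\Delta^N\theta(y)$ is bounded independently of $m$ and $n$. So for large $m$ the two terms in the bracket have the same valuation. With \eqref{dy} and \eqref{two} this gives
\[
s_+\nu+\val\det(\res)+s\nu\leq(s_++d+s_0)\nu+s\nu+\val(\eta).
\]
Thus $\val\det(\res)\leq\lg\Psi+\nu(d+s_0)$. By \eqref{kernel}, the left side is the length of $H^1_f(F,W_{E/\cO})[\vpi^m]$. Letting $m$ grow proves the first inequality.

For a finite place $v\in S$, let $C_v$ be the cotangent space at $\rho$ of the local lifting ring of \cite[Lemma 3.11]{kp}. The local condition $\mc{D}_{S,v}$ is the image of $\Hom(C_v,E/\cO)$. The proof of that lemma shows, by a purely local argument, that $\Hom(C_v,E)$ has image $H^1_f(F_v,W_E)$. So $\mc{D}_{S,v}/H^1_f(F_v,W_{E/\cO})$ has length at most $\lg(C_v)_{\mr{tor}}$. Summing over $v$ gives $h^1_{\mc{D}_S}\leq h^1_f+c_S$.

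Finally let $\br$ be irreducible. Then $H^1_{\mc{D}_S}(F,W_{E/\cO})$ is dual to the cotangent space of the global deformation ring $R^{\mr{pst}}_{\br,S}$, which surjects onto $\T(U)$ \cite[\S3]{kp}. Let $I$ be the kernel of $\lambda$ on $\T(U)$. The usual Fitting ideal inequality, together with the fact that $\lambda(\mr{Ann}\,I)$ kills $\Psi$, gives
\begin{equation}\label{lower}
h^1_{\mc{D}_S}(F,W_{E/\cO})\geq\lg(I/I^2)\geq\lg\bigl(\cO/\lambda(\mr{Ann}\,I)\bigr)\geq\lg\Psi.
\end{equation}
If $c_S=0$ then $h^1_{\mc{D}_S}=h^1_f$, so equality holds throughout.
\end{proof}

\section{Implications and future directions}
Suppose that $\br$ is irreducible and $c_S=0$ in Theorem \ref{main}. Then \eqref{lower} consists of equalities, and the Wiles--Lenstra criterion \cite[\S5]{ddt} shows that $R^{\mr{pst}}_{\br,S}\to\T(U)$ is an isomorphism of complete intersections. This includes the case where $\br$ is induced from the quadratic subfield of $F(\zeta_p)$, whether that field is real or imaginary.

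Theorem \ref{vanishing} also has an abelian consequence. Let $K$ be a CM field, and let $\mu$ be the $p$-adic character of an algebraic Hecke character of $K$. Suppose that no Hodge--Tate weight of $\mu/\mu^c$ is zero. Applying the theorem to the automorphic induction of $\mu$ gives $H^1_f(K,\mu/\mu^c)=0$. In particular one may take $K=\Q(\zeta_p)$.

Our results fall short of a complete answer in three ways. First, we do not solve problem (3). Even for irreducible $\br$, we show only that $\lg\Psi-h^1_f(F,W_{E/\cO})$ lies between $0$ and $c_S$. Identifying this difference in terms of Tamagawa factors, in the spirit of \cite{ikm2}, requires information at $p$ that our argument never uses.

Second, we do not know whether the term $\nu(d+s_0)$ can be removed by choosing the lattice well. Note that $\Psi$ does not depend on that choice, whereas $W$ does.

Third, if $[F(\zeta_p):F]\leq2$ or $\bar\mu$ is a power of $\omega$, we have proved only the bound on the exponent in Theorem \ref{vanishing}. In the latter case there are no Taylor--Wiles primes, and we needed these to make the functionals $dx_\q$ independent in Lemma \ref{coordinates}.

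\begin{thebibliography}{AHTW26}
\bibitem[AHTW26]{ahtw} L.~A'Campo, B.~Hevesi, J.~A.~Thorne, and D.~Whitmore, \emph{Adjoint Bloch--Kato Selmer groups of regular algebraic automorphic Galois representations}, arXiv:2607.11769.
\bibitem[All16]{allen} P.~B.~Allen, \emph{Deformations of polarized automorphic Galois representations and adjoint Selmer groups}, Duke Math. J. 165 (2016).
\bibitem[BK08]{bk} C.~Bonnaf\'e and R.~Kessar, \emph{On the endomorphism algebras of modular Gelfand--Graev representations}, J. Algebra 320 (2008).
\bibitem[Car94]{carayol} H.~Carayol, \emph{Formes modulaires et repr\'esentations galoisiennes \`a valeurs dans un anneau local complet}, Contemp. Math. 165 (1994).
\bibitem[DDT97]{ddt} H.~Darmon, F.~Diamond, and R.~Taylor, \emph{Fermat's last theorem}, in Elliptic curves, modular forms and Fermat's last theorem, International Press, 1997.
\bibitem[DFG04]{dfg} F.~Diamond, M.~Flach, and L.~Guo, \emph{The Tamagawa number conjecture of adjoint motives of modular forms}, Ann. Sci. \'Ec. Norm. Sup. 37 (2004).
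\bibitem[DT26]{dt} A.~Dotto and J.~A.~Thorne, \emph{On the modularity of residually reducible Galois representations of rank 2}, arXiv:2610.41764.
\bibitem[Fla90]{flach} M.~Flach, \emph{A generalisation of the Cassels--Tate pairing}, J. Reine Angew. Math. 412 (1990).
\bibitem[Hel20]{helm} D.~Helm, \emph{Curtis homomorphisms and the integral Bernstein center for $\mr{GL}_n$}, Algebra Number Theory 14 (2020).
\bibitem[IKM22]{ikm} S.~B.~Iyengar, C.~B.~Khare, and J.~Manning, \emph{Congruence modules and the Wiles--Lenstra--Diamond numerical criterion in higher codimensions}, arXiv:2206.08212.
\bibitem[IKM25]{ikm2} S.~B.~Iyengar, C.~B.~Khare, and J.~Manning, \emph{The commutative algebra of congruence ideals and applications to number theory}, arXiv:2510.05418.
\bibitem[Kha03]{khare} C.~Khare, \emph{On isomorphisms between deformation rings and Hecke rings}, Invent. Math. 154 (2003).
\bibitem[Kis04]{kisin} M.~Kisin, \emph{Geometric deformations of modular Galois representations}, Invent. Math. 157 (2004).
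\bibitem[KP26]{kp} C.~B.~Khare and S.~Patrikis, \emph{Effective bounds for adjoint Bloch--Kato Selmer groups of Hilbert modular forms}, arXiv:2611.33361.
\bibitem[Liu07]{liu} T.~Liu, \emph{Torsion $p$-adic Galois representations and a conjecture of Fontaine}, Ann. Sci. \'Ec. Norm. Sup. 40 (2007).
\bibitem[NT23]{nt} J.~Newton and J.~A.~Thorne, \emph{Adjoint Selmer groups of automorphic Galois representations of unitary type}, J. Eur. Math. Soc. 25 (2023); arXiv:1912.11265.
\bibitem[Ski09]{skinner} C.~Skinner, \emph{A note on the $p$-adic Galois representations attached to Hilbert modular forms}, Doc. Math. 14 (2009).
\bibitem[Tay06]{taylor} R.~Taylor, \emph{On the meromorphic continuation of degree two $L$-functions}, Doc. Math., Extra Volume (2006).
\bibitem[Tho16]{thorne:dihedral} J.~A.~Thorne, \emph{Automorphy of some residually dihedral Galois representations}, Math. Ann. 364 (2016); arXiv:1504.00994.
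\bibitem[Tho22]{thorne:selmer} J.~A.~Thorne, \emph{On the vanishing of adjoint Bloch--Kato Selmer groups of irreducible automorphic Galois representations}, arXiv:2207.04925.
\bibitem[Ven19]{venkatesh} A.~Venkatesh, \emph{Derived Hecke algebra and cohomology of arithmetic groups}, Forum Math. Pi 7 (2019).
\bibitem[Wil95]{wiles} A.~Wiles, \emph{Modular elliptic curves and Fermat's last theorem}, Ann. of Math. 141 (1995).
\end{thebibliography}

\end{document}
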